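\documentclass[a4paper,11pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\FP}{\mathsf{FP}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\numP}{\mathsf{\#P}}
\newcommand{\numCSP}{\mathrm{\#CSP}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ONE}{\mathrm{ONE}}
\newcommand{\ints}{\mathbb{Z}}

\title{The Complexity of Approximating \#CSP\\ with Mixed Signs and Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two dichotomies for approximating partition functions whose terms
can cancel. Both hold over every finite domain and for all arities. The
first concerns constraint functions with algebraic values of modulus one,
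with pinning allowed. Either the partition function is a quadratic Gauss
sum, computable exactly in polynomial time, or it is $\numP$-hard even to
approximate its modulus or its argument. The criterion is explicit and
decidable. The second concerns arbitrary rational weights of either sign,
with non-negative unary weights free. Either the partition function can be
approximated using an $\NP$ oracle, or both its sign and an approximation
of its modulus are $\numP$-hard to compute. From the first dichotomy we
deduce that every finite set of commuting quantum gates with algebraic
entries, of any dimension and locality, is either classically simulable or
hard to sample with multiplicative error unless the polynomial hierarchy
collapses.
\end{abstract}

\section{Introduction}

This paper proves dichotomy theorems for the approximation of partition
functions with negative and complex weights, over arbitrary finite domains.

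Bulatov, Dyer, Goldberg, Jalsenius and Richerby~\cite{BDGJR} studied how
cancellation affects the complexity of counting, and classified exact
evaluation for rational weights on the Boolean domain. Exact evaluation has
since been classified for all finite domains and algebraic complex
weights~\cite{CC}, and the criterion is now known to be
decidable~\cite{LM1}. However, exact hardness does not isolate the effect
of cancellation, because most partition functions with non-negative weights
are already $\numP$-hard. The difference appears under approximation. A sum
of non-negative terms can always be approximated with the help of an $\NP$
oracle~\cite{Stock}. When terms cancel, even the sign of the sum may be
$\numP$-hard to find.

We determine when this happens in two general settings. In the first, the
constraints contribute only signs or phases, and variables can be pinned to
constants. Here there is no middle ground: a problem is either exactly
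solvable or $\numP$-hard to approximate (Theorem~\ref{thm:main}). The
theorem also allows external fields, and it allows arbitrary additional
constraints provided that they do not distinguish elements which the phases
treat alike. The second setting is the conservative one, in which the
constraints are arbitrary rational-valued functions and all non-negative
unary weights are available (Theorem~\ref{thm:cons}). As an application of
the first theorem, we classify commuting quantum circuits
(Theorem~\ref{thm:quantum}).

\subsection{Weighted \#CSP}

Fix a finite domain $D$. A \emph{language} $(\Gamma,\Omega)$ consists of a
finite set $\Gamma$ of functions $f\colon D^r\to\mathbb{C}$, of various
arities, and a finite set $\Omega$ of functions $w\colon D\to\mathbb{C}$,
called \emph{fields}. All values are algebraic. An instance $I$ of
$\numCSP(\Gamma,\Omega)$ has a set $V$ of variables, one field
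$w_v\in\Omega$ for each variable, and a list of constraints
$f(v_1,\dots,v_r)$ with $f\in\Gamma$. Its partition function is
\[
 Z(I)=\sum_{\sigma\colon V\to D}\ \prod_{v\in V}w_v(\sigma_v)
      \prod_{f(v_1,\dots,v_r)} f(\sigma_{v_1},\dots,\sigma_{v_r})\,.
\]
A \emph{phase function} is a function all of whose values have modulus one.
The indicator function $\delta_a$ of $a\in D$ is the field that \emph{pins}
a variable to $a$. The basic case to keep in mind is that $\Gamma$ consists
of phase functions and $\Omega=\{1\}\cup\{\delta_a : a\in D\}$.

In the \emph{conservative} problem $\numCSP^+(\Gamma)$, the fields are
instead arbitrary non-negative rational-valued functions, written in binary
as part of the instance.

\subsection{Related work}

Exact dichotomies with cancellation were proved for the Boolean domain
in~\cite{BDGJR,CLX}, for one symmetric binary function in~\cite{GGJT,CCL},
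and in general in~\cite{CC}. Quadratic exponential sums are a familiar
source of tractability in this work, and the algorithm behind
Theorem~\ref{thm:main} is that of Cai, Chen, Lipton and Lu~\cite{CCLL}.
The new part of that theorem is hardness. The exact hardness proofs use
polynomial interpolation, which does not preserve approximations.

For non-negative weights, approximation is classified for Boolean relations
by Dyer, Goldberg and Jerrum~\cite{DGJ} and for conservative languages by
Chen et al.~\cite{Cons}. Yamakami~\cite{Yam} treats Boolean languages with
all complex unary weights free. To our knowledge, previous results on the
$\numP$-hardness of approximating partition functions concern particular
families of models. These include the Tutte and Jones
polynomials~\cite{GJ,Kup}, the hard-core model~\cite{BGGS} and real
two-state spin systems~\cite{FGL}. The closest predecessor of
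Theorem~\ref{thm:main} is the dichotomy of Goldberg and Guo~\cite{GG} for
the Ising model whose interaction and field are roots of unity.

Hardness of sampling from commuting circuits was first shown by Bremner,
Jozsa and Shepherd~\cite{BJS}. Bouland, Man\v{c}inska and Zhang~\cite{BMZ}
classified commuting Hamiltonians on two qubits, which may be run forwards
or backwards for arbitrary times. Theorem~\ref{thm:quantum} treats discrete
gate sets of every dimension and locality, and does not assume inverses.
Liu and Meng~\cite{LM2} classify the exact evaluation of amplitudes for
qubit gate sets.

We borrow several techniques. Limits of gadgets are studied
in~\cite{BDGJM}, and extracting maximizers by powering appears
in~\cite{BH}. Detecting proportional rows through inner products is
standard in~\cite{GGJT,CCL,CC}. Recovering an exact count by searching for a
zero is due to Goldberg and Jerrum~\cite{GJ} and to Aaronson and
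Arkhipov~\cite{AA}. The main new steps are Lemmas~\ref{lem:wild}
and~\ref{lem:simulate}. The first finds Boolean logic on a pair of cosets
in every non-Gaussian language. The second uses symmetry to turn one gadget
of constant accuracy into a simulation of exponential accuracy.

\subsection{Complexity}

All arithmetic takes place in a fixed number field, embedded in
$\mathbb{C}$. We call a partition function \emph{strongly hard} if each of
the following tasks is $\numP$-hard under polynomial-time Turing
reductions, even on instances with $Z(I)\neq0$:
\begin{itemize}
\item approximating $|Z(I)|$ within a factor of $2$;
\item approximating $\arg Z(I)$ within $\pi/3$.
\end{itemize}
For real weights, the second task is to compute the sign. By taking
disjoint copies of an instance, the factor $2$ can be replaced by
$2^{|I|^{1-\varepsilon}}$ for any fixed $\varepsilon>0$. By Toda's
theorem~\cite{Toda}, a strongly hard function has no randomized
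polynomial-time approximation, even with an $\NP$ oracle, unless the
polynomial hierarchy collapses.

\subsection{Organization of the paper}

Section~\ref{sec:notation} defines the relevant classes of functions and
languages. Section~\ref{sec:dich} states the three theorems and gives the
algorithm for the first. Section~\ref{sec:red} collects reductions.
Sections~\ref{sec:tame} and~\ref{sec:wild} analyse the sets that gadgets
can define, and Section~\ref{sec:proof} completes the proof of
Theorem~\ref{thm:main}. Sections~\ref{sec:cons} and~\ref{sec:quantum} prove
the other two theorems.

\section{Some notation}\label{sec:notation}

We write $[P]$ for the truth value of a statement $P$, and $1_X$ for the
indicator function of a set $X$. Except in the conservative problem, we
assume that the language satisfies the following.
\begin{itemize}
\item[(P1)] $\Omega$ contains $\delta_a$ for every $a\in D$.
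\item[(P2)] The support of every field is contained in the support of some
non-negative field.
\end{itemize}
The supports of the non-zero non-negative fields are called \emph{sorts}.
In the basic case, the sorts are $D$ and the singletons. For each sort $S$,
fix a non-negative field $p_S$ with support $S$, and a base point
$c_S\in S$.

A \emph{probe} consists of a phase function $f\in\Gamma$, one of its
argument positions, and a product $Y$ of sorts for the remaining positions.
Write $f(x,y)$ with $x$ in the chosen position and $y\in Y$, and let $y_0$
be the tuple of base points of $Y$. For $x\in S$, put
\[
 \chi_y(x)=\frac{f(x,y)\,f(c_S,y_0)}{f(c_S,y)\,f(x,y_0)}\,.
\]
Let $\varphi(x)$ be the vector of all these numbers, over all probes and
all $y$. It lies in a torus $A_S$, whose group operation we write
additively. Set $B_S=\varphi(S)$. This finite set contains
$0=\varphi(c_S)$. Elements of $S$ with the same image are \emph{twins}. A
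function on a product of sorts is a \emph{class function} if it factors
through $\varphi$ in each argument. We identify it with the corresponding
function on a product of sets $B_S$.

Let $U_S$ be the multiplicative group generated by the functions on $S$
obtained from a phase function in $\Gamma$ by fixing all arguments but one.
A product of these generators, without inverses, is a \emph{word}. By (P1),
a word can be applied to a variable by adding constraints. For
$u\in U_S$ and a field $w$ supported in $S$, define the \emph{mass}
\[
 m_{w,u}(b)=\sum_{a\in S:\ \varphi(a)=b}w(a)u(a)\qquad(b\in B_S)\,.
\]

\subsection{Classes of functions and languages}

\begin{definition}
A language satisfying (P1) and (P2) is \emph{phase-resolved} if every
member of $\Gamma$ that is not a phase function restricts to a class
function on every product of sorts.
\end{definition}

The last condition is automatic if $\Gamma$ consists of phase functions. It
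is also automatic if there are no twins, whatever the other members of
$\Gamma$ may be. In a phase-resolved language, each $f\in\Gamma$ factors on
each product of sorts as
\begin{equation}\label{eq:factor}
 f(x_1,\dots,x_r)=f^\circ(\varphi(x_1),\dots,\varphi(x_r))\,
 u_1(x_1)\cdots u_r(x_r)\,,
\end{equation}
where the $u_i$ are words. For a phase function, we obtain $u_i$ by fixing
the other arguments to their base points. This works because
$f(x,y)/f(x,y_0)$ depends on $x$ only through $\chi_y(x)$. For any other
function, we take $u_i=1$.

\begin{definition}
A function $g$ on a finite abelian group is \emph{Gaussian} if it is zero,
or if its support is a coset $a+H$ and $q(x)=g(a+x)/g(a)$ satisfies
\[
 q(x+y)=q(x)q(y)\beta(x,y)\qquad(x,y\in H)\,,
\]
where $\beta$ is a character of $H$ in each argument. A phase-resolved
language is \emph{Gaussian} if every $B_S$ is a subgroup of $A_S$, and all
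the functions $f^\circ$ and $m_{w,u}$ are Gaussian.
\end{definition}

Since $q(nx)=q(x)^n\beta(x,x)^{n(n-1)/2}$, we have $q^{2|H|}=1$. The
rational Gaussian functions on $\ints_2^r$ are the pure affine functions of
degree at most two of~\cite{BDGJR}.

For the conservative problem, a \emph{gadget} is an instance with some
distinguished variables, its \emph{terminals}. Its function is obtained by
summing over the other variables only. Two vectors \emph{overlap} if they
are linearly independent and their supports intersect.

\begin{definition}
A finite set $\Gamma$ of rational-valued functions is \emph{frustrated} if
there are a set $A\subseteq D$ and gadget functions $s(x)$ and
$N(x,\bar y)$ of $\numCSP^+(\Gamma)$ such that
\begin{itemize}
\item $s$ is nowhere zero on $A$ and takes both signs there, and
\item the rows $N(a,\cdot)$, $a\in A$, are non-zero and two of them
overlap.
\end{itemize}
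\end{definition}

\section{The dichotomies}\label{sec:dich}

\begin{theorem}\label{thm:main}
Let $(\Gamma,\Omega)$ be a phase-resolved language over any finite domain.
If it is Gaussian, then $\numCSP(\Gamma,\Omega)$ is in $\FP$. Otherwise,
$\numCSP(\Gamma,\Omega)$ is strongly hard. It is decidable which case
holds.
\end{theorem}
\begin{proof}
The algorithm is Lemma~\ref{lem:easy} and decidability is
Lemma~\ref{lem:decide}. Hardness follows from Lemmas~\ref{lem:one}
and~\ref{lem:simulate}.
\end{proof}

\begin{theorem}\label{thm:cons}
Let $\Gamma$ be a finite set of rational-valued functions over any finite
domain. If $\Gamma$ is frustrated, then $\numCSP^+(\Gamma)$ is strongly
hard. Otherwise, with an $\NP$ oracle, the sign of $Z(I)$ can be computed
in polynomial time and $|Z(I)|$ has a fully polynomial randomized
approximation scheme.
\end{theorem}
\begin{proof}
Combine Lemmas~\ref{lem:conshard} and~\ref{lem:conseasy} with Stockmeyer's
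approximate counting theorem~\cite{Stock}.
\end{proof}

A finite set of unitary gates on $d$-dimensional qudits is \emph{commuting}
if any two applications of its gates commute, on whichever qudits they act.
Circuits start in a given computational basis state and are measured in the
computational basis.

\begin{theorem}\label{thm:quantum}
For every commuting gate set with algebraic entries, one of the following
holds.
\begin{enumerate}
\item All marginal output probabilities can be computed exactly in
polynomial time.
\item Approximating output probabilities within any constant factor is
$\numP$-hard. Moreover, no classical polynomial-time sampler matches all
output probabilities within a constant factor, unless the polynomial
hierarchy collapses.
\end{enumerate}
\end{theorem}

This is proved in Section~\ref{sec:quantum}.

\begin{example}
Consider the Potts interaction $f(x,y)=\omega^{[x=y]}$ on $d\geq3$ states,
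with $|\omega|=1$ and $\omega\neq1$. There are no twins. If the language is
Gaussian, the quotient of two rows of $f$ is a multiple of a non-trivial
character, so $2\,\mathrm{Re}\,\omega+d-2=0$. Hence the model with pinning
is strongly hard unless $d=3$ and $\omega^3=1$, or $d=4$ and $\omega=-1$.
In these cases $f$ is given by a quadratic form on $\ints_3$ or
$\ints_2^2$.
\end{example}

\begin{example}
Pinning cannot be omitted from Theorem~\ref{thm:main}. Let
$D=\{0,1,2\}^2$ and $f(x,y)=(-1)^{[x_1=2][y_2=2]}$. The twin classes have
sizes $4,2,2,1$, so the language is not Gaussian. Without pinning, summing
over the second coordinate of each variable gives a factor $1$ or $3$. Thus
$Z$ is in $\numP$ and can be approximated with an $\NP$ oracle.
\end{example}

Our theorems do not classify all weighted languages. Outside their
hypotheses there are models with mixed signs that are hard to evaluate
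exactly and yet have efficient approximation schemes~\cite{FGL}. We also
make no claim about deciding whether a language is frustrated.

\begin{lemma}\label{lem:easy}
The partition function of a Gaussian language is in $\FP$. This remains
true if the reciprocals of its phase functions are allowed as constraints.
\end{lemma}
\begin{proof}
Give each variable a sort containing the support of its field. Apply
\eqref{eq:factor} to every constraint, collect the unary factors at $v$
into $u_v$, and sum within twin classes. Then $Z(I)$ is a sum, over a
product of groups $B_S$, of a product of masses $m_{w_v,u_v}$ and functions
$f^\circ$ or $1/f^\circ$. Each factor is a Gaussian function $g$ on a group
$G$ of bounded order. If none is zero, write each as
\[
 g(x)=\frac{g(a)}{|G|}\sum_{h\in H}\ \sum_{\xi\in\widehat G}
      q(h)\,\xi(x-a-h)\,.
\]
Let $N$ be twice the least common multiple of the orders of these groups.
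Parametrize each $B_S$, $H$ and $\widehat G$ by a surjective homomorphism
from a power of $\ints_N$. This multiplies the sum by a known factor. In
these coordinates,
\[
 q\Bigl(\sum_i x_ie_i\Bigr)=\prod_i q(e_i)^{x_i}
 \beta(e_i,e_i)^{x_i(x_i-1)/2}\prod_{i<j}\beta(e_i,e_j)^{x_ix_j},
\]
where $q^N=1$ and $\beta^{N/2}=1$. So $Z(I)$ is a known multiple of
$\sum_{x\in\ints_N^n}e^{2\pi iQ(x)/N}$ for a quadratic integer polynomial
$Q$. Such sums are computable in polynomial time~\cite{CCLL}.
\end{proof}

\begin{lemma}\label{lem:decide}
It is decidable whether a phase-resolved language is Gaussian.
\end{lemma}
\begin{proof}
Only the masses need attention, as $U_S$ may be infinite. Up to scalars,
there are finitely many Gaussian functions on $B_S$. So the set $V_0$ of
vectors $u\in\mathbb{C}^S$ for which every $m_{w,u}$ is Gaussian is a
computable finite union of subspaces. Let $V_{k+1}$ consist of those
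$u\in V_k$ with $g^{\pm1}u\in V_k$ for every generator $g$ of $U_S$. This
descending chain of algebraic sets stabilizes. Compute it until
$V_{k+1}=V_k$, and test whether $1\in V_k$.
\end{proof}

\section{Useful reductions}\label{sec:red}

\subsection{Limits of gadgets}

Fix a phase-resolved language. In this setting, the terminals of a gadget
have a sort instead of a field, so that its function is defined on a
product of sorts. For use in Section~\ref{sec:quantum}, we require that no
constraint of a gadget repeats a variable.

Let $\W$ be the set of limits of scalar multiples of gadget functions. By
continuity, $\W$ is closed under products, under adding dummy arguments,
and under summing an argument against a field supported in its sort. The
last operation includes pinning. A set is \emph{definable} if its indicator
function is in $\W$. We make no assumption about the rate at which limits
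are approached.

\begin{lemma}\label{lem:max}
Let $g\in\W$ be non-zero and let $R$ be the set on which $|g|$ is largest.
Then $R$ is definable, and $\W$ contains the function that equals $1/g$ on
$R$ and $0$ elsewhere.
\end{lemma}
\begin{proof}
Scale $g$ so that $|g|=1$ on $R$. There are integers $n_k\to\infty$ with
$g^{n_k}\to1$ on $R$. Take the limits of $g^{n_k}$ and $g^{n_k-1}$.
\end{proof}

In particular, $\W$ contains the reciprocal of every phase function in
$\Gamma$, and hence every $U_S$.

\begin{lemma}\label{lem:const}
Let $h(x,y)\in\W$, where $x$ and $y$ are tuples, and suppose that $|h|$ is
the indicator function of a non-empty set $X\times Y$. Then the set of
$x\in X$ for which $h(x,\cdot)$ is constant on $Y$ is definable.
\end{lemma}
\begin{proof}
The empty set is definable, so assume that such an $x$ exists. Sum $h$ over
$y$ against the fields $p_S$. By the triangle inequality, the result has
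largest modulus exactly at the required $x$. Apply Lemma~\ref{lem:max}.
\end{proof}

\subsection{Linear equations}

\begin{lemma}\label{lem:linear}
For all integers $n_1,\dots,n_k$, the relation
$\sum_jn_j\varphi(x_j)=0$ on $S^k$ is definable. All the class functions
$f^\circ$ and $m_{w,u}$ belong to $\W$.
\end{lemma}
\begin{proof}
For each probe, $h(x,y)=\prod_j\chi_y(x_j)^{n_j}$ is in $\W$ and equals $1$
at $y=y_0$. By Lemma~\ref{lem:const}, the set of $x$ for which it equals
$1$ for all $y$ is definable. Intersect these sets over all probes. Next,
$f^\circ\in\W$ by \eqref{eq:factor}. Finally,
$m_{w,u}(\varphi(x))=\sum_{x'}w(x')u(x')[\varphi(x')=\varphi(x)]$.
\end{proof}

We often treat a tuple of variables as a single \emph{block}, with values
in a product $B=B_{S_1}\times\dots\times B_{S_k}$ inside a torus $A$.
Linear equations between blocks and constants from $B$ are definable, by
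Lemma~\ref{lem:linear} and pinning. Summing a class function $g$ over a
block, against the fields $p_S$, gives $\sum_{b\in B}\mu(b)g(b)$. Here $\mu$
is a product of masses $m_{p_S,1}$, so it is positive and belongs to $\W$.

\subsection{From approximation to counting}

The next two lemmas apply in the conservative setting as well.

\begin{lemma}\label{lem:search}
Let $\nu$ be a $\numP$-hard function with positive integer values of
polynomial length. Suppose that, from an input for $\nu$ and an integer
$t\geq1$, we can compute in polynomial time an instance $I$ and a number
$C\neq0$ with
\[
 \bigl|Z(I)/C-(100(\nu-t)+1)\bigr|\leq 1/100\,.
\]
Then $Z$ is strongly hard.
\end{lemma}
\begin{proof}
Note that $Z(I)\neq0$. An approximation to $\arg Z(I)$ reveals whether
$\nu\geq t$, so binary search finds $\nu$.

An approximation to $|Z(I)|$ gives, for $t\leq\nu$, an estimate $E$ of
$100(\nu-t)+1$ within a factor of $3$. Start with $t=1$. If $E\leq3$ then
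$t=\nu$. Otherwise $t<\nu$, and we increase $t$ by
$\max\{1,\lfloor E/300\rfloor\}$. This lies between $(\nu-t)/18$ and
$\nu-t$, so the search ends after polynomially many steps.
\end{proof}

A \emph{one-in-three system} $F$ has Boolean variables, exponents
$e_v\geq0$ written in unary, and \emph{clauses}, which are triples of
distinct variables. A solution $\sigma$ gives the value $1$ to exactly one
variable in each clause. Put
$Y_\lambda(F)=\sum_\sigma\lambda^{\sum_ve_v\sigma_v}$, summing over all
solutions.

\begin{lemma}\label{lem:one}
Let $\lambda\neq1$ be algebraic with $|\lambda|=1$. Suppose that from $F$
we can compute in polynomial time an instance $I$ and a number $C\neq0$
with $|Z(I)/C-Y_\lambda(F)|\leq1$. Then $Z$ is strongly hard.
\end{lemma}
\begin{proof}
One-in-three systems simulate Boolean circuits with uniquely determined
auxiliary variables. The clauses $(a,b,t)$, $(a,c,t)$, $(b,c,t)$ force
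$t=1$ and $a=b=c=0$. The clause $(x,x',0)$ gives negation. The clauses
$(z,r,\neg x)$, $(z,r',\neg y)$, $(r,r',r'')$ give $z=x\wedge y$.

Some power of $\lambda$ has negative real part, and its conjugate is a
limit of powers of $\lambda$. Hence there are integers $j_1,j_2\geq0$ and
real algebraic $\alpha_1,\alpha_2\geq0$ with
$\alpha_1\lambda^{j_1}+\alpha_2\lambda^{j_2}=-1$.

Let $\nu$ be one more than the number of satisfying assignments of a given
formula. Build a circuit with two distinguished gates, called flags, that
accepts exactly $1000(100\nu+1)$ inputs with neither flag set, exactly
$\lfloor10^5t\alpha_i\rfloor$ inputs with only flag $i$ set, and no others.
Convert it to a system $F$, with exponent $j_i$ on flag $i$ and $0$
elsewhere. Then $Y_\lambda(F)$ is within $2$ of $1000(100(\nu-t)+1)$, and
Lemma~\ref{lem:search} applies.
\end{proof}

\section{Tame sets}\label{sec:tame}

In this section and the next, all functions are class functions and $B$ is
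a product of sets $B_S$. A \emph{coset} is a coset of a finite subgroup of
the ambient torus.

\begin{definition}
A non-empty definable set $X\subseteq B$ is \emph{tame} if, for every $n$,
every non-empty definable subset of $X^n$ is a coset. Otherwise it is
\emph{wild}.
\end{definition}

Powers of tame sets are tame, and so are their non-empty definable subsets.
The following construction is used for both tame and wild sets.

\begin{lemma}\label{lem:three}
Let $g\in\W$ be a function on $B$. Suppose that the set where $|g|$ is
largest is a coset $M=a+H$, and that $g$ does not vanish identically
outside $M$. Let $b$ maximize $|g|$ outside $M$, and let $L$ be the set of
$x\in B\cap(b+H)$ with $|g(x)|=|g(b)|$. Let $T$ be the set of triples with
sum $2a+b$ that have two entries in $M$ and one in $L$. Then $T$ is
definable and is not a coset.
\end{lemma}
\begin{proof}
Scale so that $|g(a)|=1$, and consider $g(x)g(y)g(z)[x+y+z=2a+b]$. The
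equation prevents all three entries from lying in $M$. If two lie outside
$M$, the modulus is at most $|g(b)|^2<|g(b)|$. If exactly one does, that
entry lies in $b+H$. So the largest modulus is $|g(b)|$, attained exactly
on $T$, and Lemma~\ref{lem:max} applies. The set $T$ contains $(b,a,a)$,
$(a,b,a)$ and $(a,a,b)$. It does not contain the sum of the first two minus
the third, which is $(b,b,2a-b)$.
\end{proof}

\begin{lemma}\label{lem:tame}
Let $X$ be tame. Then $\mu$ is constant on $X$, and the restriction of any
$g\in\W$ to $X$ is Gaussian, once $X$ is translated to a subgroup.
\end{lemma}
\begin{proof}
Replace $g$ by $g1_X$ and assume that it is non-zero. The set where $|g|$
is largest is definable, so it is a coset $M=a+H$. By
Lemma~\ref{lem:three}, $g$ vanishes outside $M$. Applying this to $\mu$
shows that $\mu$ is constant on $X$. We can therefore substitute a linear
expression for an argument in $X$, by summing over a block that is
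constrained to equal that expression.

For $t\in H$ and $x\in M$, let $g_t(x)=g(x+t)/g(x)$. This belongs to $\W$
as a function of $(a+t,x)\in M^2$. Let $R$ be the set of
$(t_1,t_2,t_3)\in H^3$ for which $g_{t_1}/(g_{t_2}g_{t_3})$ is constant on
$M$. By Lemma~\ref{lem:const}, $R+(a,a,a)$ is definable. Since $R$ contains
$0$, it is a subgroup. It contains $(t,t,0)$ and $(t',0,t')$, and hence
$(t+t',t,t')$. Thus
\[
 \beta(t,t')=\frac{g(x+t+t')\,g(x)}{g(x+t)\,g(x+t')}
            =\frac{g_{t'}(x+t)}{g_{t'}(x)}
\]
does not depend on $x$. The last expression shows that $\beta$ is a
character in $t$, and by symmetry it is one in $t'$.
\end{proof}

By Lemmas~\ref{lem:linear} and~\ref{lem:tame}, the language is Gaussian if
every product $B$ is tame.

\section{Wild sets}\label{sec:wild}

We now show that a non-Gaussian language can express Boolean logic. The two
truth values are represented by cosets of one subgroup.

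\begin{lemma}\label{lem:wild}
Suppose that the language is not Gaussian. Then some product $B$ contains
distinct tame cosets $P_0=a+K$ and $P_1=b+K$ such that
\[
 \ONE=(P_1\times P_0\times P_0)\cup(P_0\times P_1\times P_0)
      \cup(P_0\times P_0\times P_1)
\]
is definable.
\end{lemma}
\begin{proof}
Some product $B$ is wild. Choose a wild $X\subseteq B$ that is minimal
under inclusion. Call a non-negative function \emph{uneven} if it is not
constant on its support.

We first find an uneven function in $\W$ supported in $X$. If $\mu$ is not
constant on $X$, take $\mu1_X$. Otherwise, choose a non-empty definable
$R\subseteq X^n$ that is not a coset, and a tuple $r\in R$. The function
\[
 G(x)=1_R(x)\cdot\bigl|\{(y,y')\in R^2 : y'-y=x-r\}\bigr|
\]
is in $\W$ and has support $R$, and $G(r)=|R|$. If $G$ were constant on
$R$, we would have $R+x-r=R$ for all $x\in R$, making $R$ a coset. So $G$
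is uneven. Now take an uneven $G\in\W$ supported in $X^n$ with $n$ least,
and suppose that $n>1$. Each non-zero slice $G(x_1,\cdot)$ takes a single
non-zero value $\gamma(x_1)$, on a set of some size $\nu(x_1)$. Summing $G$
and $G^2$ over the other blocks shows that $\gamma\nu$ and $\gamma^2\nu$
are in $\W$. Both are constant on their common support, so $\gamma$ is too,
a contradiction. Hence $n=1$.

Let $g\in\W$ be uneven and supported in $X$. The set $M$ where it is
largest is a proper definable subset of $X$, so $M$ is a tame coset $a+H$.
Take $b$, $L$ and $T$ from Lemma~\ref{lem:three}. By Lemma~\ref{lem:tame},
$\mu$ has a constant value $\mu_0$ on $M$. Since
\[
 \sum_z\mu(z)\,1_M(z)\,1_T(x,a,z)=\mu_0\,1_L(x)\,,
\]
the set $L$ is definable. It is a proper subset of $X$, so it is a tame
coset $b+K$, with $K\leq H$, and $\mu$ has a constant value $\mu_1$ on it.
Put $P_0=a+K$ and $P_1=L$. Summing $[z=x+b-a]$ over $z\in L$ shows that
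$P_0$ is definable. It is tame because it lies in $M$.

Next we define $P=P_0\cup P_1$. The function
$\pi(x)=\sum_{y,z}\mu(y)\mu(z)1_T(x,y,z)$ equals $2|K|\mu_0\mu_1$ on $M$,
equals $|H|\mu_0^2$ on $L$, and vanishes elsewhere. Two elements of
$M\cup L$ with sum $a+b$ cannot both lie in $M$ or both in $L$, because
$b-a\notin H$. So one lies in $P_1$ and the other in $P_0$. It follows that
\[
 \sum_{x'}\mu(x)\mu(x')\,\pi(x)\pi(x')\,[x+x'=a+b]
\]
is a positive multiple of $1_P(x)$.

Finally, let $E(x,x')=1_P(x)1_P(x')[x-x'\in K]$. This is in $\W$, as we see
by summing $[y=x-x'+a]$ over $y\in P_0$. The function
\[
 \sum_{x',y',z'}\mu(x')\mu(y')\mu(z')\,1_T(x',y',z')\,
 E(x,x')E(y,y')E(z,z')
\]
equals $|K|^2\mu_0^2\mu_1$ on $\ONE$ and vanishes elsewhere.
\end{proof}

\section{Proving the dichotomy}\label{sec:proof}

Lemma~\ref{lem:wild} gives no bound on the size of the gadgets that
approximate $\ONE$. Taking powers of one such gadget suppresses the
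unwanted triples, but it may also magnify small differences between the
wanted ones. We therefore first make the wanted weights exactly equal.
Tameness does this within each of the three boxes that make up $\ONE$, and
symmetry does it between the boxes.

\begin{lemma}\label{lem:simulate}
Every non-Gaussian phase-resolved language satisfies the hypothesis of
Lemma~\ref{lem:one}. In the instances produced, no constraint repeats a
variable, and $|C|\geq2^{-\mathrm{poly}(|F|)}$.
\end{lemma}
\begin{proof}
Take $B$, $P_0=a+K$ and $P_1=b+K$ from Lemma~\ref{lem:wild}. A word on a
block means a product of words on its variables.

\emph{The phase.} Since $b-a\notin K$, some continuous character $\chi$ of
the torus $A$ is trivial on $K$ and has $\lambda=\chi(b-a)\neq1$. It is a
monomial in the coordinates of $A$. So $\lambda$ is algebraic, and
$\chi\circ\varphi$ equals a quotient $h_1/h_2$ of words, up to a constant
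of modulus one. On $P_i$ we have $\chi=\chi(a)\lambda^i$.

\emph{The clause gadget.} Choose a gadget on three blocks whose function,
after scaling, is within $1/10$ of the indicator function of $\ONE$ at
every point. Let $G$ be the product of six copies of it, one for each
permutation of the blocks. Applying \eqref{eq:factor} to each of its
constraints gives
\[
 G(x,y,z)=G^\circ(\varphi(x),\varphi(y),\varphi(z))\,u(x)u(y)u(z)\,,
\]
where $u$ is a word and $G^\circ\in\W$ is symmetric.

The function $G^\circ$ is nowhere zero on $P_1\times P_0\times P_0$. Since
$\mu$ is constant on $P_1$, the function $G^\circ(x+b-a,y,z)$ on $P_0^3$ is
in $\W$, so it is Gaussian by Lemma~\ref{lem:tame}. Hence, for
$N=2|K|^3$, the power $(G^\circ)^N$ has a constant value $\kappa\neq0$ on
this box. By symmetry it equals $\kappa$ on all of $\ONE$. Outside $\ONE$
its modulus is at most $9^{-6N}|\kappa|\leq|\kappa|/2$.

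\emph{The instance.} Let $F$ have $n$ variables. For each variable $v$,
create two blocks $x_v$ and $x'_v$ with the fields $p_S$. Create one more
block $o$, pinned to a tuple with image in $P_0$. Place $kN$ copies of $G$
on $(x_{v_1},x_{v_2},x_{v_3})$ for each clause $(v_1,v_2,v_3)$, and on
$(x_v,x'_v,o)$ for each $v$. Let $m$ be the total number of these triples.
The integer $k$ is chosen below.

These gadgets contribute words $u^i$ to $x_v$ and $u^j$ to $x'_v$, for some
$i$ and $j$. Apply $u^jh_1^{e_v}$ to $x_v$ and $u^ih_2^{e_v}$ to $x'_v$.
Both blocks now carry the word $W_v=u^{i+j}h_2^{e_v}$. In addition $x_v$
carries $\chi^{e_v}$, up to a constant of modulus one. Lastly, apply to
both blocks a word $W'_v$ with $|W_vW'_v-1|\leq1/2$ everywhere. Such a word
can be found in a fixed finite list, because the closure of the set of
words is a compact group.

\emph{Its value.} Let $p$ be the product of the fields on a block, and put
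\[
 Z_{v,i}=\sum_{x:\ \varphi(x)\in P_i}p(x)W_v(x)W'_v(x)\,,
 \qquad\text{so that}\quad |Z_{v,i}|\geq\mu(P_i)/2\,.
\]
A configuration puts all $m$ triples in $\ONE$ precisely when there is a
solution $\sigma$ of $F$ with $\varphi(x_v)\in P_{\sigma_v}$ and
$\varphi(x'_v)\in P_{1-\sigma_v}$ for all $v$. The configurations belonging
to $\sigma$ have total weight $C\lambda^{\sum_ve_v\sigma_v}$, where
\[
 C=\zeta\,\kappa^{km}\prod_vZ_{v,0}Z_{v,1}
\]
and $\zeta$ is an explicit constant of modulus one. The number $C$ does not
depend on $\sigma$ and is computable in polynomial time. All remaining
configurations together contribute at most
$2^{-k}|\kappa|^{km}\mu(B)^{2n}$ in modulus. For a suitable $k=O(n)$, this
is at most $|C|$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{The conservative case}\label{sec:cons}

In this section $\Gamma$ is rational-valued and gadgets are those of
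$\numCSP^+(\Gamma)$. A statement holds for \emph{generic} fields if it
holds for all positive rational fields outside the zero set of some
non-zero polynomial.

\begin{lemma}\label{lem:conshard}
If $\Gamma$ is frustrated, then $\numCSP^+(\Gamma)$ is strongly hard.
\end{lemma}
\begin{proof}
Take $A$, $s$ and $N$ from the definition. For generic fields on $\bar y$,
with product $w$, let
$M(x,x')=\sum_{\bar y}w(\bar y)N(x,\bar y)N(x',\bar y)$. Its diagonal
entries on $A$ are positive. Whenever rows $a$ and $a'$ of $N$ overlap, the
restriction $M_0$ of $M$ to $\{a,a'\}$ is positive definite and has no zero
entry.

Suppose first that, for some overlapping pair, a unary gadget function has
opposite signs at $a$ and $a'$. Identify $\{a,a'\}$ with $\{0,1\}$. Up to
scalars, all rational unary weights on this pair are then available. They
turn $M_0$ into $\gamma^{xy}$ with $\gamma>1$. Summing
$\gamma^{z(x_1+x_2+x_3)}$ over $z$, with weights $(-\gamma^j,1)$, gives
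$\gamma^{x_1+x_2+x_3}-\gamma^j$. The product of these functions over
$j\in\{0,2,3\}$ is a non-zero multiple of $[x_1+x_2+x_3=1]$. So
Lemma~\ref{lem:one} applies with $\lambda=-1$.

Otherwise, fix an overlapping pair $a,a'$. Then $M_0$ is entrywise
positive, and $s$ has the same sign at $a$ and $a'$. Choose $c\in A$ where
$s$ has the other sign. Row $c$ overlaps neither row $a$ nor row $a'$. It
cannot be proportional to one of them, since it would then overlap the
other. So its support is disjoint from theirs, and $M(a,c)=M(a',c)=0$.

Given a connected graph with $m$ edges, put $M$ on every edge and restrict
every vertex to $\{a,a',c\}$. At one vertex, use $s$ and a field to apply
the weights $\pm(1,1,-\tau)$, for any rational $\tau\geq0$. The partition
function is $\pm(Z_0-\tau M(c,c)^m)$, where $Z_0$ is the partition function
of the graph with edge weights $M_0$. Computing $Z_0$ is $\numP$-hard,
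because $M_0$ is symmetric, positive and of rank two~\cite{BG}. After
clearing denominators, Lemma~\ref{lem:search} applies.
\end{proof}

\begin{lemma}\label{lem:conseasy}
Suppose that $\Gamma$ is not frustrated. Given $I$, we can compute in
polynomial time, with an $\NP$ oracle, a rational $C$ and an instance $I'$
with non-negative weights such that $Z(I)=CZ(I')$ and $Z(I')>0$.
\end{lemma}
\begin{proof}
Use the oracle to find the set $A_v$ of values that each variable $v$ takes
in configurations of non-zero weight. If there are no such configurations,
take $C=0$. Otherwise restrict each variable to $A_v$, and regard each
constraint as a function of its distinct variables.

An \emph{$I$-gadget} is a gadget whose variables are labelled by variables
of $I$, and whose constraints are label-preserving copies of constraints of
$I$. A variable labelled $v$ has a field supported in $A_v$. Every
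configuration of $I$ lifts to every $I$-gadget, and different
configurations of a gadget contribute different monomials in its fields.
So, for generic fields on the sets $A_v$, fixing one terminal to any of its
values leaves a non-zero function.

Call $v$ \emph{signed} if some $I$-gadget with a single terminal, labelled
$v$, has a function taking both signs. Taking both signs and having
overlapping rows are open conditions, so they survive a perturbation to
generic fields. Hence a signed $v$ has such a function $s_v$ that is
nowhere zero on $A_v$. Since $\Gamma$ is not frustrated, we also obtain the
first of the following three claims.

\emph{Claim 1.} The rows of an $I$-gadget function, indexed by a terminal
with a signed label, never overlap.

\emph{Claim 2.} An $I$-gadget function whose terminals all have unsigned
labels does not take both signs. Otherwise, choose points of opposite sign
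at least Hamming distance. The function vanishes at all other points of the
subcube between them. Restricting to this subcube, and summing over all
terminals except one at which the points differ, shows that its label is
signed.

\emph{Claim 3.} Let $f(\bar x,\bar y)$ be a constraint, where $\bar x$
lists its signed variables and $\bar y$ the others. Then $f$ has rank one
as a matrix. To see this, fix $i$ and generic fields on the $x_j$ with
$j\neq i$. Summing over those variables gives a non-zero row $r_a(\bar y)$
for each value $a$ of $x_i$. If $s_{x_i}$ has opposite signs at $a$ and
$c$, then by Claim~2 no rational linear combination of $r_a$ and $r_c$
takes both signs. So $r_a$ and $r_c$ are proportional, and it follows that
all the $r_a$ are proportional. Thus, for generic fields with product $w$,
the direction of $\sum_{\bar x}w(\bar x)f(\bar x,\cdot)$ does not change
when we change one field, and hence does not depend on $w$. These vectors
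span the row space of $f$, which proves the claim.

The algorithm splits each constraint into factors on disjoint sets of
variables, as finely as possible. This splitting refines every other one.
It then separates $I$ into connected components. In a component where no
factor takes both signs, it replaces each factor by its absolute value and
records the sign in $C$. These components form $I'$.

By Claims~2 and~3, every variable in any other component is signed. We
evaluate such a component exactly, by an oracle version of the rank-one
elimination in~\cite{CCL2}. Let $F_n$ be the product of its factors and
fields, and let $F_t(x_1,\dots,x_t)$ be the sum of $F_n$ over
$x_{t+1},\dots,x_n$. Pinning the other components shows that $F_t$ is a
multiple of an $I$-gadget function. By Claim~1, its non-zero rows
$F_t(\cdot,a)$ are pairwise proportional or disjointly supported. Choose a
set $T_t$ of representatives of the proportionality classes. Then
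$F_{t-1}(\bar x)=\sum_{a\in T_t}m_t(a)F_t(\bar x,a)$, where $m_t(a)$ is the
sum of the ratios of the rows in the class of $a$ to row $a$. At most one
term is non-zero. By induction,
\[
 F_t(\bar x)=\sum_{\bar y\in T_{t+1}\times\dots\times T_n}
 F_n(\bar x,\bar y)\prod_{j>t}m_j(y_j)\,,
\]
again with at most one non-zero term. Suppose that $T_j$ and $m_j$ are
known for $j>t$. The oracle can then decide whether two rows of $F_t$ have
a common support point, and find their values at such a point. This
determines $T_t$ and $m_t$. The numbers involved have polynomial length,
being sums of boundedly many ratios of values of $F_t$. Working down from
$t=n$, we obtain $F_0$.
\end{proof}

\section{Commuting circuits}\label{sec:quantum}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
We first diagonalize the gates, by the argument of Bravyi and
Vyalyi~\cite{BV}. Single out one qudit of a gate and write the gate as
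$\sum_jA_j\otimes B_j$, with the $B_j$ linearly independent. Two gates that
share only their chosen qudits commute with each other and with each
other's inverses. Hence all the matrices $A_j$ and their adjoints commute.
They have a common orthonormal eigenbasis $(e_a)_{a\in D}$ with algebraic
entries, and in this basis every gate is diagonal.

Let $\Gamma$ be the set of phase functions formed by these diagonals. For a
computational basis state $s$ of one qudit, put
$\psi_s(a)=\langle e_a|s\rangle$. Let $\Omega$ consist of all
$\overline{\psi_t}\psi_s$ and all $\delta_a$. This language is
phase-resolved. An amplitude is the partition function of the instance
that gives the field $\overline{\psi_t}\psi_s$ to a qudit with input $s$
and output $t$.

Suppose that the language is Gaussian. A marginal probability is the
partition function of two copies of the circuit, one of them conjugated,
which share their unmeasured variables. These variables have the fields
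$|\psi_s|^2$. So Lemma~\ref{lem:easy} gives the first alternative.

Suppose that the language is not Gaussian. We must remove the pinned
variables from an instance $I$ produced by Lemmas~\ref{lem:one}
and~\ref{lem:simulate}. Introduce a constant number of \emph{reference}
qudits $z_{a,i}$, one for each $a\in D$ and each argument position $i$.
Replace every variable pinned to $a$ that occurs in position $i$ by
$z_{a,i}$. This gives a circuit $J$ with specified inputs and outputs on
the other qudits. Its gadget function satisfies $Z_J(z^*)=Z(I)$, where
$z^*_{a,i}=a$.

Write $z\equiv z^*$ if $|Z_{J'}(z)|=|Z_{J'}(z^*)|$ for every circuit gadget
$J'$ on the reference qudits. Fix a circuit and its inputs, and let its
outputs $t$ vary. For each $z$, the squared moduli of the resulting gadget
functions form a probability distribution $P_z(t)$. By placing finitely
many circuits side by side, we can arrange that $P_z\neq P_{z^*}$ for every
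$z\not\equiv z^*$. For these $z$, Gibbs' inequality gives
\[
 \sum_tP_{z^*}(t)\log P_z(t)<\sum_tP_{z^*}(t)\log P_{z^*}(t)\,,
\]
where $t$ ranges over the support of $P_{z^*}$ and the left side may be
$-\infty$. The inequalities persist when the coefficients $P_{z^*}(t)$ are
replaced by sufficiently close positive rationals $n_t/n$. Let $H$ be the
gadget containing $n_t$ copies of the circuit with output $t$, for each
$t$. Then $Z_H(z^*)\neq0$, and $|Z_H(z)|<|Z_H(z^*)|$ whenever
$z\not\equiv z^*$.

Give the reference qudits inputs $s_j$ with $\psi_{s_j}(z^*_j)\neq0$, and
attach $J$ and $k$ copies of $H$. The probability that all the other qudits
give their specified outputs is
\[
 \sum_z\Bigl(\prod_j|\psi_{s_j}(z_j)|^2\Bigr)|Z_H(z)|^{2k}|Z_J(z)|^2
 =c\,|Z_H(z^*)|^{2k}\bigl(|Z(I)|^2+O(\theta^k)\bigr)
\]
for constants $c>0$ and $\theta<1$, since $|Z_J|\leq1$. Our hard instances
have $|Z(I)|\geq2^{-\mathrm{poly}(|I|)}$, so a polynomial $k$ makes the
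error negligible. The displayed probability is a sum of constantly many
full output probabilities. By Theorem~\ref{thm:main}, approximating these
within any constant factor is $\numP$-hard.

Finally, a classical sampler with constant multiplicative error would give
such approximations in randomized polynomial time with an $\NP$
oracle~\cite{Stock}. By Toda's theorem~\cite{Toda}, the polynomial
hierarchy would then collapse.
\end{proof}

\end{document}
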